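\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}
\usepackage{enumerate}

\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pos}{\mathcal{P}}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Schatten classes and nonpositive curvature:\\ Snowflakes, ideals, and symmetric subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Schoenberg, the metric $\|x-y\|_p^{p/2}$ on $L_p$ is Hilbertian for $0<p\le 2$. Much of the metric theory of $L_1$ rests on this fact. For the nuclear norm it fails badly: the Schatten classes $S_p$, $1\le p<2$, do not embed into Hilbert space even coarsely.
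\smallskip

We show that the theorem holds for matrices, isometrically and with the same exponent, once Hilbert space is replaced by a space of nonpositive curvature. Thus $S_p$ embeds coarsely into a Hadamard space if and only if $p\le 2$, and every inequality between squared distances that holds in Hadamard spaces holds for the nuclear norm with the squares removed. A bi-Lipschitz version extends to all unitary ideals whose diagonal embeds into $L_p$. We also construct, for $1\le p<2$, a subspace of a noncommutative $L_p$ space which has a symmetric basis but does not embed into the commutative $L_p$. Junge and Xu had shown that no such subspace exists when $p>2$.
\end{abstract}

\section{Introduction}

Many inequalities between distances in $L_1$ are proved in two steps. One checks the inequality for squared Euclidean distances, and then one invokes Schoenberg's theorem~\cite{Sch}: for $0<p\le 2$ the metric space $(L_p,\|x-y\|_p^{p/2})$ is isometric to a subset of Hilbert space. Now let $S_p$ be the Schatten class, in which the norm of a matrix is the $\ell_p$ norm of its singular values. Here the second step is unavailable. A Banach space that embeds uniformly or coarsely into Hilbert space is isomorphic to a subspace of $L_r$ for $r<1$~\cite{AMM,Ran}, and $S_p$ is not such a space unless $p=2$. As a result, inequalities with short proofs in $L_1$ stayed open in $S_1$ for many years~\cite{MN,NS}, and have only recently been settled, one at a time~\cite{JLW,LWZ}.

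We consider three problems about what remains of the classical theory when $p<2$.
\begin{enumerate}[I{.}]
\item Does $S_p$ embed coarsely into a Hadamard space? Is there any Banach space that embeds coarsely into a Hadamard space but not into Hilbert space?
\item Which unitary ideals embed into a noncommutative $L_p$ space?
\item Is every subspace of a noncommutative $L_p$ space with a symmetric basis isomorphic to a subspace of $L_p$?
\end{enumerate}
The range $p>2$ is understood. Eskenazis, Mendel and Naor~\cite{EMN}, answering a question of Gromov, proved that $\ell_p$ then embeds coarsely into no Hadamard space. Junge and Xu~\cite{JX} classified the symmetric subspaces and the unitary ideals in noncommutative $L_p$ for $p>2$, and their answer to (III) is positive. The formulations above are ours. To our knowledge, (I) and (III) were unresolved for every $1\le p<2$.

A \emph{Hadamard space} is a complete metric space in which every two points $x,y$ have a midpoint $w$ with
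$$
d(z,w)^2+\tfrac14 d(x,y)^2\le \tfrac12 d(z,x)^2+\tfrac12 d(z,y)^2\qquad\text{for all } z.
$$
A map $f$ is a \emph{coarse embedding} if $\omega(d(x,y))\le d(f(x),f(y))\le\Omega(d(x,y))$ for some finite nondecreasing functions $\omega,\Omega$ with $\omega(t)\to\infty$ as $t\to\infty$. A \emph{noncommutative $L_p$ space} is a space $L_p(\M,\tau)$, where $\M$ is a von Neumann algebra with a normal faithful semifinite trace $\tau$ and $\|x\|_p^p=\tau(|x|^p)$; see~\cite{PX}. The reader may think of matrices throughout. Linear structure is always over $\R$.

\subsection{Results and techniques}

\noindent{\bf Snowflakes.} Our main theorem answers problem (I), in isometric form.

\begin{theorem}\label{thm:main}
Let $0<p\le2$. For every noncommutative $L_p$ space there are a Hadamard space $(Y,d)$ and a map $f:L_p(\M,\tau)\to Y$ such that
$$
d(f(x),f(y))^2=\|x-y\|_p^p\qquad\text{for all } x,y\in L_p(\M,\tau).
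$$
\end{theorem}

The exponent is best possible. Together with~\cite{EMN}, the theorem shows that $S_p$ embeds coarsely into a Hadamard space exactly when $p\le 2$. It also restores the two-step method.

\begin{corollary}\label{cor:transfer}
Suppose that $\sum a_{ij}d(y_i,y_j)^2\le\sum b_{ij}d(y_i,y_j)^2$ for all points $y_1,\dots,y_n$ of every Hadamard space. Then $\sum a_{ij}\|x_i-x_j\|_p^p\le\sum b_{ij}\|x_i-x_j\|_p^p$ for all $0<p\le 2$ and all $x_1,\dots,x_n\in L_p(\M,\tau)$.
\end{corollary}

The closest earlier results concern individual inequalities. Luo, Wang and Zhou~\cite{LWZ} proved the metric Kwapie\'n--Sch\"utt inequality in noncommutative $L_1$, as asked in~\cite{NS}, and its quadratic form in Hadamard spaces, as asked in~\cite{EMN}. By Corollary~\ref{cor:transfer} the second of these results implies the first. Jiao, Luo and Wu~\cite{JLW} proved that $S_1$ has sharp metric cotype $2$. Applied to the cotype inequality of~\cite{EMN}, the corollary gives
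$$
\sum_{i=1}^n\E\|f(x+me_i)-f(x)\|_p^p\le\left(4\sqrt n+m\right)^2\,\E\|f(x+\e)-f(x)\|_p^p
$$
for even $m$ and all $f:\mathbb{Z}_{2m}^n\to L_p(\M,\tau)$, where $x\in\mathbb{Z}_{2m}^n$ and $\e\in\{-1,1\}^n$ are uniform. For $p=1$ this is a first moment form of their theorem. Both inequalities now hold for every $0<p\le2$, with constants independent of $p$.

The proof of Theorem~\ref{thm:main} is short. The additive group of matrices acts on the cone of positive definite matrices by unipotent transformations, and the distances along an orbit can be computed exactly. We then integrate over all dilations of the orbit. Integration over scales is Schoenberg's device. Virosztek~\cite{Vir} used it on the positive cone, in a related way, to show that the square root of the quantum Jensen--Shannon divergence is a metric.

\bigskip
\noindent{\bf Unitary ideals.} Let $E$ be a Banach space with a normalized $1$-symmetric basis, so that the norm is invariant under permutations and sign changes of the coordinates. Write $E^n$ for the span of the first $n$ basis vectors. Let $S_E^n$ be the space of $n\times n$ matrices, normed by the $E$-norm of the singular values, and let $S_E$ be the completion of $\bigcup_n S_E^n$. The next theorem reduces the finite-dimensional form of problem (II) to the diagonal.

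\begin{theorem}\label{thm:ideal}
Let $0<r\le 2$ and assume that $E$ has cotype $2$. The spaces $S_E^n$ embed linearly into noncommutative $L_r$ spaces with bounded distortion if and only if the spaces $E^n$ do. In that case $(S_E,\|x-y\|^{r/2})$ admits a bi-Lipschitz embedding into a Hadamard space.

In particular, if $E$ embeds coarsely into Hilbert space then $S_E$ embeds coarsely into a Hadamard space.
\end{theorem}

For $r\ge1$ nothing is lost by assuming cotype $2$, since noncommutative $L_r$ has it~\cite{PX}. The linear embedding is a sum of independent tensor copies. This construction comes from Junge's work on embedding $S_p$ into noncommutative $L_1$~\cite{Jun}. With the known obstructions we obtain a full answer for mixed norms.

\begin{corollary}\label{cor:mixed}
For $1\le p,q<\infty$, the space $\ell_q(S_p)$ embeds coarsely into a Hadamard space if and only if $q\le p\le2$.
\end{corollary}

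\bigskip
\noindent{\bf Symmetric subspaces.} The subspaces of $L_1$ with a symmetric basis are averages of Orlicz spaces~\cite{BDC,KS}. We show that noncommutative $L_p$ contains new ones, so the answer to problem (III) is negative.

\begin{theorem}\label{thm:sym}
Let $1\le p<2$ and $\kappa=\frac1p-\frac12$.
\begin{enumerate}[(a)]
\item There is a subspace of $L_p([0,1];S_p)$ with a $1$-symmetric basis which is not isomorphic to a subspace of $L_r$ for any $0<r\le 2$. It has no coarse or uniform embedding into Hilbert space.
\item For all large $n$ there is an $n$-dimensional subspace of $S_p$ with a $1$-symmetric basis, every linear embedding of which into $L_1$ has distortion at least $c_p(\log n/\log\log n)^{\kappa/4}$, where $c_p>0$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:main}, the space in (a) embeds coarsely into a Hadamard space. Taking $p>1$, we see that the two kinds of embeddability differ even for uniformly convex spaces with a symmetric basis. In (b) the distortion can never exceed $O(\log n)$, so the worst case lies between two powers of $\log n$. We do not determine the exponent.

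The basis is a sequence of i.i.d.\ random matrices, in which each entry is seen by vectors of one particular sparsity. This is a probabilistic form of Davis's method for placing an unconditional basis inside a symmetric one (see~\cite[Section~3.b]{LT1}), built from the three-valued random variables of Rosenthal~\cite{Ros}.

\section{Snowflakes of noncommutative $L_p$ in nonpositive curvature}\label{sec:main}

Let $\mathcal N$ be a von Neumann algebra with a normal faithful finite trace $\sigma$, not necessarily normalized. Denote by $\Pos(\mathcal N)$ the set of positive invertible elements of $\mathcal N$, with the metric
$$
d(P,Q)=\left(\sigma\left[\log^2\left(P^{-1/2}QP^{-1/2}\right)\right]\right)^{1/2}.
$$
We need two facts. For every invertible $g\in\mathcal N$ the map $P\mapsto gPg^*$ is an isometry, and the completion of $\Pos(\mathcal N)$ is a Hadamard space. For matrices these are classical~\cite[Chapter~6]{Bha}. For general $\mathcal N$ see~\cite{AL} and~\cite[Section~5.1]{BHL}.

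Everything rests on the following computation.

\begin{lemma}\label{lem:orbit}
Suppose that $\tau$ is finite, and give $\mathcal N=M_2(\M)$ the trace $\mathrm{Tr}\otimes\tau$. For $a\in\M$ put
$$
u(a)=\begin{pmatrix}1&2a\\0&1\end{pmatrix},\qquad P(a)=u(a)u(a)^*\in\Pos(\mathcal N).
$$
Then $d(P(a),P(b))^2=8\,\tau\left(\arsinh^2|a-b|\right)$ for all $a,b\in\M$.
\end{lemma}

\begin{proof}
Since $u(a)=u(b)u(a-b)$, the isometry $Q\mapsto u(b)Qu(b)^*$ sends the pair $(P(a-b),1)$ to the pair $(P(a),P(b))$. We may therefore take $b=0$. We have
$$
P(a)=\begin{pmatrix}1+4aa^*&2a\\2a^*&1\end{pmatrix},\qquad
P(a)^{-1}=\begin{pmatrix}1&-2a\\-2a^*&1+4a^*a\end{pmatrix}.
$$
Set $L=\log P(a)$. Adding the two matrices gives
$$
4\sinh^2(L/2)=P(a)+P(a)^{-1}-2=4\begin{pmatrix}aa^*&0\\0&a^*a\end{pmatrix}.
$$
By functional calculus, $L^2=4\diag\left(\arsinh^2|a^*|,\arsinh^2|a|\right)$. The two diagonal entries have the same trace, by the polar decomposition of $a$. Finally, $d(P(a),1)^2$ is the trace of $L^2$.
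\end{proof}

Hadamard spaces are closed under rescaling, under $\ell_2$-sums and under ultraproducts; see~\cite{BH}. The last property has a standard consequence.

\begin{lemma}\label{lem:limit}
Let $X_0$ be a dense subset of a metric space $(X,\rho)$, and let $D\ge1$. Suppose that for every finite $A\subseteq X_0$ and every $\e>0$ there is a map $f_{A,\e}$ from $A$ to a Hadamard space with
$$
\rho(x,y)-\e\le d(f_{A,\e}(x),f_{A,\e}(y))\le D\rho(x,y)+\e\qquad(x,y\in A).
$$
Then there is a map $f$ from $X$ to a Hadamard space with $\rho(x,y)\le d(f(x),f(y))\le D\rho(x,y)$.
\end{lemma}

\begin{proof}
Fix $x_0\in X_0$. Direct the pairs $(A,\e)$ with $x_0\in A$ by increasing $A$ and decreasing $\e$, and choose an ultrafilter that contains all tails. Let $Y$ be the ultraproduct of the target spaces, with base points $f_{A,\e}(x_0)$. The maps $f_{A,\e}$ induce a map $X_0\to Y$ with the required bounds. It extends to $X$ because $Y$ is complete.
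\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $p=2$ the space is a Hilbert space, so let $p<2$. The function $t\mapsto\arsinh^2(t^{-1/p})$ is decreasing on $(0,\infty)$. It is $O(\log^2 t)$ at $0$ and $O(t^{-2/p})$ at infinity, so its integral $I_p$ is finite. A change of variables gives
\begin{equation}\label{eq:int}
\lambda^p=\frac1{I_p}\int_0^\infty\arsinh^2\left(\lambda t^{-1/p}\right)dt\qquad(\lambda\ge0).
\end{equation}
For an integer $N\ge1$ let $h=N^{-1/2}$ and
$$
\psi_N(\lambda)=\frac h{I_p}\sum_{j=1}^N\arsinh^2\left(\lambda(jh)^{-1/p}\right).
$$
By monotonicity, $\psi_N(\lambda)$ is at most $\lambda^p$, and it is at least the contribution of the interval $[h,(N+1)h]$ to the right side of~\eqref{eq:int}. Hence $\psi_N(\lambda)\to\lambda^p$ as $N\to\infty$.

Assume first that $\tau$ is finite. Let $Y_N$ be the $\ell_2$-sum of $N$ copies of the completion of $\Pos(M_2(\M))$, with the metric multiplied by $\sqrt{h/(8I_p)}$. Define $f_N:\M\to Y_N$ by
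$$
f_N(a)=\left(P\left((jh)^{-1/p}a\right)\right)_{j=1}^N.
$$
By Lemma~\ref{lem:orbit}, and dominated convergence for the spectral distribution of $|a-b|$,
$$
d(f_N(a),f_N(b))^2=\tau\left(\psi_N(|a-b|)\right)\longrightarrow\tau\left(|a-b|^p\right)=\|a-b\|_p^p.
$$

In general, let $X_0$ be the union of the algebras $e\M e$ over all projections $e\in\M$ of finite trace. This set is dense in $L_p(\M,\tau)$. Each of its finite subsets lies in a single algebra $e\M e$, on which $\tau$ is finite. Now apply Lemma~\ref{lem:limit} with $D=1$ and $\rho(x,y)=\|x-y\|_p^{p/2}$.
\end{proof}

Corollary~\ref{cor:transfer} follows by taking $y_i=f(x_i)$.

\begin{remark}
The exponent $p/2$ cannot be increased, even for bi-Lipschitz embeddings of the diagonal $\ell_p\subseteq S_p$. In a Hadamard space, the sum of the squared diagonals of a quadrilateral is at most the sum of its squared sides. By Enflo's induction~\cite{Enf} the same holds for the diagonals and edges of any image of $\{0,1\}^n$. An embedding of $(\ell_p,\|x-y\|_p^\theta)$ with distortion $D$ therefore forces $n^{2\theta/p}\le D^2n$ for all $n$.
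\end{remark}

\begin{remark}
When $\M$ is a matrix algebra, $f_N(a)$ is the single matrix $P(a\otimes\Delta)$ written in blocks, where $\Delta=\diag((jh)^{-1/p})_{j\le N}$. So every finite subset of $(S_p,\|x-y\|_p^{p/2})$, $p<2$, embeds with distortion $1+\e$ into one of the symmetric spaces $GL_k(\mathbb C)/U(k)$. The weights $j^{-1/p}$ are those of the series representation of $p$-stable random variables, as used by Marcus and Pisier~\cite{MP}.
\end{remark}

\section{From a symmetric space to its unitary ideal}\label{sec:ideal}

By a theorem of Maurey (see~\cite[Theorem~1.f.16]{LT2}), a Banach lattice of cotype $2$ is $2$-concave. For our space $E$ this means that there is a constant $C$, depending only on the cotype $2$ constant, such that every random vector $v\in E^n$ with finitely many values satisfies
\begin{equation}\label{eq:concave}
\left(\E\|v\|_E^2\right)^{1/2}\le C\left\|\left((\E v_i^2)^{1/2}\right)_{i=1}^n\right\|_E.
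\end{equation}
It follows that resampling the coordinates of a vector roughly preserves its norm.

\begin{lemma}\label{lem:sample}
Let $\lambda\in E^n$, let $i_1,\dots,i_n$ be independent and uniform in $\{1,\dots,n\}$, and put $Z=\|(\lambda_{i_1},\dots,\lambda_{i_n})\|_E$. For $0<r\le2$,
$$
\tfrac14(32C^2)^{-1/r}\|\lambda\|_E\le(\E Z^r)^{1/r}\le\sqrt2\,C\|\lambda\|_E.
$$
\end{lemma}

\begin{proof}
Let $\nu_i$ be the size of the set $J_i=\{j:i_j=i\}$. For each nonempty $J_i$, place the number $\nu_i\lambda_i$ at one position of $J_i$ and zeros at the others. Each vector so obtained is a rearrangement of $(\nu_i\lambda_i)_i$, and their average is $(\lambda_{i_j})_j$. Hence $Z\le\|(\nu_i\lambda_i)_i\|_E$. As $\E\nu_i^2\le2$, inequality~\eqref{eq:concave} gives $\E Z^2\le2C^2\|\lambda\|_E^2$. This proves the upper bound.

Deleting repetitions shows that $Z\ge\|(\lambda_i\mathbf 1_{\{\nu_i\ge1\}})_i\|_E$. Since $\Pr(\nu_i\ge1)\ge\frac12$, Jensen's inequality gives $\E Z\ge\frac12\|\lambda\|_E$. By the Paley--Zygmund inequality, $Z\ge\frac14\|\lambda\|_E$ with probability at least $1/(32C^2)$.
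\end{proof}

We shall use the following result twice. It combines the theorems of Aharoni, Maurey and Mityagin~\cite{AMM} and of Randrianarivony~\cite{Ran} with Nikishin's factorization theorem; see~\cite[Chapter~8]{BL}.

\begin{theorem}[\cite{AMM,Ran}]\label{thm:AMM}
A Banach space that embeds uniformly or coarsely into Hilbert space is isomorphic to a subspace of some $L_r(\mu)$ for every $0<r<1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ideal}]
The diagonal matrices form a copy of $E^n$ in $S_E^n$, which gives one implication. For the other, choose $A_1,\dots,A_n\in L_r(\M,\tau)$ with
$$
\|\lambda\|_E\le\Big\|\sum_{j}\lambda_jA_j\Big\|_r\le D\|\lambda\|_E\qquad(\lambda\in\R^n),
$$
where $D$ does not depend on $n$. For a Hermitian $n\times n$ matrix $x$, let $x^{(j)}\in M_n^{\otimes n}$ be the tensor product with $x$ in position $j$ and the identity elsewhere. Give $M_n^{\otimes n}$ its normalized trace, and define the linear map
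$$
Tx=\sum_{j=1}^n x^{(j)}\otimes A_j\in L_r\left(M_n^{\otimes n}\otimes\M\right).
$$
If $v$ is a unitary with $vxv^*=\diag(\lambda)$, then conjugation by $v^{\otimes n}\otimes1$ makes $Tx$ block diagonal, with one block for each $(i_1,\dots,i_n)$. Therefore
$$
\|Tx\|_r^r=\E\Big\|\sum_{j=1}^n\lambda_{i_j}A_j\Big\|_r^r.
$$
By Lemma~\ref{lem:sample}, $\|Tx\|_r$ is equivalent to $\|\lambda\|_E=\|x\|_{S_E}$, with constants that depend only on $C$, $D$ and $r$. A general matrix $x$ is first replaced by the Hermitian matrix $\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$, whose norm lies between $\|x\|_{S_E}$ and $2\|x\|_{S_E}$.

Composing these maps with those of Theorem~\ref{thm:main}, we embed the spaces $(S_E^n,\|x-y\|^{r/2})$ into Hadamard spaces with bounded distortion. Lemma~\ref{lem:limit} then embeds $S_E$.

Finally, if $E$ embeds coarsely into Hilbert space, then it is isomorphic to a subspace of $L_{1/2}$ by Theorem~\ref{thm:AMM}. It has cotype $2$ by Khintchine's inequality, so the above applies with $r=\frac12$.
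\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixed}]
If $q\le p\le2$ then $\ell_p$ is isometric to a subspace of $L_q$. Theorem~\ref{thm:ideal} gives a map $f$ from $S_p$ to a Hadamard space $Y$ such that $d(f(x),f(y))^2$ is equivalent to $\|x-y\|_p^q$. Applying $f$ in each coordinate embeds $\ell_q(S_p)$ coarsely into the $\ell_2$-sum of copies of $Y$ based at $f(0)$.

If $p>2$, then already $\ell_p$ has no coarse embedding into a Hadamard space~\cite{EMN}. Suppose then that $q>p$. The quadratic Kwapie\'n--Sch\"utt inequality~\cite[Theorem~3.1]{LWZ} states that, for even $n$, every map $F$ from the $n\times n$ matrices over $\mathbb F_2$ to a Hadamard space satisfies
$$
\frac1n\sum_{j=1}^n\E\, d\Big(F\Big(x+\sum_{k=1}^ne_{jk}\Big),F(x)\Big)^2\le K\,\E\, d\Big(F\Big(x+\sum_{j=1}^ne_{jk_j}\Big),F(x)\Big)^2.
$$
Here $x$ and $k_1,\dots,k_n$ are independent and uniform, and $K$ does not depend on $n$. Let $f$ be a coarse embedding of $\ell_q(\ell_p)\subseteq\ell_q(S_p)$ with moduli $\omega,\Omega$. View $x$ as a zero-one matrix whose rows lie in $\ell_p$, and take $F(x)=f(n^{-1/q}x)$. We get $\omega(n^{1/p-1/q})^2\le K\Omega(1)^2$ for all even $n$, which is impossible.
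\end{proof}

\section{A symmetric subspace with no commutative model}\label{sec:sym}

The proof of Theorem~\ref{thm:sym} compares two random matrices. Fix an integer $s\ge2$ and let $m=s^2$. For $1\le j,k\le m$ let $g_{jk}$ be standard Gaussian variables. Let $\eta_{jk}$, $\alpha_j$ and $\beta_k$ be $\{0,1\}$-valued, with $\E\eta_{jk}=1/m$ and $\E\alpha_j=\E\beta_k=1/s$. All these variables are independent. Put
$$
G=\left(g_{jk}\eta_{jk}\right)_{j,k},\qquad H=\left(g_{jk}\sqrt{(\alpha_j+\beta_k)/s}\right)_{j,k}.
$$
The matrix $G$ has about $m$ scattered entries, while $H$ lives on about $2s$ rows and columns. In a Schatten class with $p<2$ this makes $H$ much smaller than $G$. No subspace of $L_r$ behaves in this way.

\begin{lemma}\label{lem:compare}
For $0<r<2$, every linear map $T:M_m(\R)\to L_r(\mu)$ satisfies $\E\|TG\|_r^r\le3\,\E\|TH\|_r^r$.
\end{lemma}

\begin{proof}
By Fubini's theorem we may assume that $T$ is real valued. Write $w_{jk}=T(e_{jk})^2$, $\rho_j=\frac1s\sum_kw_{jk}$ and $\gamma_k=\frac1s\sum_jw_{jk}$. Conditionally on $\eta,\alpha,\beta$, the variables $TG$ and $TH$ are centered Gaussians with variances
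$$
U=\sum_{j,k}\eta_{jk}w_{jk}\qquad\text{and}\qquad V=\sum_j\alpha_j\rho_j+\sum_k\beta_k\gamma_k.
$$
So we must show that $\E U^{r/2}\le3\,\E V^{r/2}$. Now $u^{r/2}$ is a constant multiple of $\int_0^\infty\min\{1,tu\}\,t^{-1-r/2}dt$, and the numbers $w_{jk}$ may be rescaled. It is thus enough to prove that
\begin{equation}\label{eq:trunc}
\E\min\{1,U\}\le3\,\E\min\{1,V\}.
\end{equation}

Call row $j$ heavy if $\rho_j\ge1$ and light otherwise, and classify the columns in the same way by $\gamma_k$. Suppose that there are $a$ heavy rows and $b$ heavy columns. Set
$$
\Theta_1=\frac{a+b}s,\qquad\Theta_2=\frac1s\Big(\sum_{j\text{ light}}\rho_j+\sum_{k\text{ light}}\gamma_k\Big),\qquad\Theta=\Theta_1+\Theta_2.
$$
The probability that $\eta_{jk}=1$ for some entry whose row and column are both heavy is at most $ab/m\le\Theta_1^2$. Every other entry lies in a light row or a light column, so these entries contribute at most $\Theta_2$ to $\E U$. Hence
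$$
\E\min\{1,U\}\le\min\{1,\Theta_1^2+\Theta_2\}\le\min\{1,\Theta\}.
$$
On the other hand, $\E e^{-\alpha_j\rho_j}=1-\frac1s(1-e^{-\rho_j})\le\exp\left(-\frac1{2s}\min\{1,\rho_j\}\right)$, and likewise for the columns. By independence,
$$
\E\min\{1,V\}\ge1-\E e^{-V}\ge1-e^{-\Theta/2}\ge\tfrac13\min\{1,\Theta\}.
$$
This proves~\eqref{eq:trunc}.
\end{proof}

We now build the symmetric basis. Fix $1\le p<2$, let $\delta=\kappa/2$, and define $q$ by $\frac1q=\frac1p-\delta=\frac12+\delta$. Let $y_1,y_2,\dots$ be a finite or infinite list of distinct matrix units in $S_p$. Let $N_1<N_2<\cdots$ be positive integers, one for each $y_a$, such that the numbers
\begin{equation}\label{eq:eps}
\e_b=\sum_{a\ne b}\left(\frac{\min\{N_a,N_b\}}{\max\{N_a,N_b\}}\right)^\delta\qquad\text{satisfy}\qquad\sum_b\e_b\le10^{-5}.
\end{equation}
Let $\theta_{ia}$ be independent symmetric $\{-1,0,1\}$-valued random variables with $\Pr(\theta_{ia}\ne0)=1/N_a$. They are defined on a probability space $\Sigma$, separate from the one that carries $G$ and $H$. Put
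$$
X_i=\sum_aN_a^{1/q}\theta_{ia}\,y_a\in L_p(\Sigma;S_p).
$$
The $a$-th term has norm $N_a^{-\delta}$, so the series converges by~\eqref{eq:eps}. The $X_i$ are nonzero, independent, symmetric and identically distributed. They therefore form a $1$-symmetric basic sequence. Below, $\|\cdot\|$ denotes the norm of $L_p(\Sigma;S_p)$.

Choose disjoint sets of indices $B_b$ with $|B_b|=N_b$, and let
$$
z_b=N_b^{-1/q}\sum_{i\in B_b}X_i,\qquad\xi_b=\sum_{i\in B_b}\theta_{ib}.
$$

\begin{lemma}\label{lem:block}
For every $b$ we have $\|z_b-\xi_by_b\|\le\e_b$, $\E\xi_b^2=1$ and $\E|\xi_b|^p\ge1/e$.
\end{lemma}

\begin{proof}
The coefficient of $y_a$ in $z_b$ is $(N_a/N_b)^{1/q}W_a$, where $W_a=\sum_{i\in B_b}\theta_{ia}$ and $\E W_a^2=N_b/N_a$. If $a<b$, the $L_p$ norm of this coefficient is at most its $L_2$ norm, which equals $(N_a/N_b)^\delta$. If $a>b$, we use that $W_a$ is an integer, so that $\E|W_a|^p\le\E W_a^2$. The $L_p$ norm of the coefficient is then at most $(N_b/N_a)^{1/p-1/q}=(N_b/N_a)^\delta$. Summing over $a\ne b$ gives the first assertion.

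Since $\xi_b=W_b$, we have $\E\xi_b^2=1$. With probability $(1-1/N_b)^{N_b-1}\ge1/e$, exactly one summand of $\xi_b$ is nonzero, and then $|\xi_b|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Suppose that the list $(y_a)$ contains all the matrix units $e_{jk}$ with $j,k\le m=s^2$. When $y_b=e_{jk}$, write $z_{jk},\xi_{jk},\e_{jk}$ for $z_b,\xi_b,\e_b$. For $A\in M_m(\R)$ let $JA=\sum A_{jk}z_{jk}$ and $A\circ\xi=(A_{jk}\xi_{jk})_{j,k}$. By Lemma~\ref{lem:block},
\begin{equation}\label{eq:approx}
\big|\,\|JA\|-\|A\circ\xi\|\,\big|\le\sum_{j,k}\e_{jk}|A_{jk}|.
\end{equation}

\begin{claim}\label{claim}
We have $\E\|JH\|\le3s^{1+\kappa}$. With probability at least $\frac1{100}$ we have $\|JG\|\ge\frac1{200}s^{1+2\kappa}$.
\end{claim}

\begin{proof}
The matrix $H\circ\xi$ has rank at most $R=\sum_j\alpha_j+\sum_k\beta_k$. By H\"older's inequality, its $S_p$ norm is at most $R^\kappa$ times its $S_2$ norm. As $\E\xi_{jk}^2=1$ and $p\le 2$, this gives $\|H\circ\xi\|\le R^\kappa\|H\|_{S_2}$. We have $\E R=2s$, $\E\|H\|_{S_2}^2=2s^2$ and $2\kappa\le1$. By the Cauchy--Schwarz and Jensen inequalities,
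$$
\E\|H\circ\xi\|\le(2s)^\kappa\sqrt2\,s\le2s^{1+\kappa}.
$$
Since $\E|H_{jk}|\le1$, the first assertion follows from~\eqref{eq:eps} and~\eqref{eq:approx}.

Let $I$ be the set of pairs $(j,k)$ such that $\eta_{jk}=1$, $|g_{jk}|\ge1$, and $\eta$ vanishes on the rest of row $j$ and of column $k$. Each such pair contributes a singular value $|g_{jk}\xi_{jk}|$ to $G\circ\xi$, so $\|G\circ\xi\|^p\ge|I|/e$. Moreover $|I|\le m$, and
$$
\E|I|=m\left(1-\tfrac1m\right)^{2m-2}\Pr(|g_{11}|\ge1)\ge\frac m{24}.
$$
Hence $|I|\ge m/48$ with probability at least $1/48$, and on this event $\|G\circ\xi\|\ge m^{1/p}/131$. By Markov's inequality and~\eqref{eq:eps}, the sum $\sum\e_{jk}|G_{jk}|$ exceeds $10^{-3}$ with probability at most $1/100$. Since $m^{1/p}=s^{1+2\kappa}$, the second assertion follows from~\eqref{eq:approx}.
\end{proof}

Let $0<r\le1$, and let $T$ be a linear map from the span of the $z_{jk}$ to $L_r(\mu)$ with $\|z\|\le\|Tz\|_r\le D\|z\|$. We apply Lemma~\ref{lem:compare} to $TJ$. By Claim~\ref{claim} and Jensen's inequality,
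$$
\frac1{100}\left(\frac{s^{1+2\kappa}}{200}\right)^r\le\E\|TJG\|_r^r\le3\,\E\|TJH\|_r^r\le3\left(3Ds^{1+\kappa}\right)^r.
$$
Thus
\begin{equation}\label{eq:D}
D\ge\frac{s^\kappa}{600\cdot300^{1/r}}.
\end{equation}

For (a), let $(y_a)$ list all the matrix units, take $\Sigma=[0,1]$, and let $N_a=\Lambda^{a^2}$. Then $\sum_b\e_b\le2\sum_{b\ge2}(b-1)\Lambda^{-\delta(2b-1)}$, so~\eqref{eq:eps} holds for a large integer $\Lambda$. Now~\eqref{eq:D} applies for every $s$. The closed span of the $X_i$ is therefore not isomorphic to a subspace of $L_r$ for $r\le1$. The same follows for $1<r\le2$, since $L_r$ then embeds into $L_1$. Theorem~\ref{thm:AMM} excludes coarse and uniform embeddings into Hilbert space.

For (b), list only the $K=s^4$ matrix units of $M_m$, and let $N_a=\Lambda^a$ with $\Lambda=\lceil(10^5K^2)^{1/\delta}\rceil$. Then~\eqref{eq:eps} holds. The sets $B_b$ fit into $\{1,\dots,n\}$ as soon as $n\ge\Lambda^{K+1}$, and $\log\Lambda^{K+1}=O_p(s^4\log s)$. So we can take $s$ of order $(\log n/\log\log n)^{1/4}$. The variables $X_1,\dots,X_n$ can be defined on a finite probability space $\Sigma$. For such $\Sigma$, the space $L_p(\Sigma;S_p^m)$ is isometric to a space of block diagonal matrices in $S_p$. Inequality~\eqref{eq:D} with $r=1$ completes the proof.
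\end{proof}

A routine dyadic argument shows that part (b) cannot be improved beyond a logarithm. It applies to symmetric subspaces of noncommutative $L_p$ for $1\le p\le2$, whose cotype $2$ constants are bounded.

\begin{proposition}
If $E^n$ has a $1$-symmetric basis and satisfies~\eqref{eq:concave}, then it embeds linearly into $L_1$ with distortion at most $2C(1+\log_2n)$.
\end{proposition}

\begin{proof}
Let $\varphi(t)$ be the norm of a sum of $t$ basis vectors, and let $x_1^*\ge x_2^*\ge\cdots$ be the numbers $|x_i|$ in decreasing order. For $t\le n$, assign the coordinates independently and uniformly to $t$ classes. Let $y_l$ be the Euclidean norm of the restriction of $x$ to class $l$, and put $|x|_t=\frac{\varphi(t)}t\,\E\sum_{l=1}^ty_l$. This norm is a sum of Euclidean seminorms, so it embeds isometrically into $L_1$.

Fix the assignment. In each class $l$ with $y_l\ne0$, place the number $y_l$ at a single position $i$, chosen with probability $x_i^2/y_l^2$. The resulting random vector $v$ is a rearrangement of $y$ and has $\E v_i^2=x_i^2$. So $\|y\|_E\le C\|x\|_E$ by~\eqref{eq:concave}. Averaging over permutations gives $\frac{\varphi(t)}t\sum_ly_l\le\|y\|_E$. Hence $|x|_t\le C\|x\|_E$.

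The $t$ largest coordinates of $x$ meet at least $t/2$ classes on average, so $|x|_t\ge\frac12\varphi(t)x_t^*$. Splitting $x^*$ into dyadic blocks gives $\|x\|_E\le\sum_t\varphi(t)x_t^*$, where $t$ runs over the powers of $2$ in $[1,n]$. The sum of the norms $|x|_t$ over these $t$ therefore lies between $\frac12\|x\|_E$ and $C(1+\log_2n)\|x\|_E$.
\end{proof}

\end{document}
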